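\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\def\RV{{\rm RV}}\def\VF{{\rm VF}}\def\rv{{\rm rv}}
\def\acl{{\rm acl}}\def\dcl{{\rm dcl}}\def\rk{{\rm rk}}
\def\rad{{\rm rad}\,}\def\pt{{\rm pt}}\def\Vol{{\rm Vol}}
\def\cO{{\mathcal O}}\def\cG{{\mathcal G}}\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}\def\cX{{\mathcal X}}\def\cL{{\mathcal L}}
\def\mm{{\mathfrak m}}\def\NN{{\mathbf N}}\def\LL{{\mathbf L}}

\begin{document}

\title{Wild $b$-minimality and the tilting of definable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an integral in the style of Hrushovski and Kazhdan over an arbitrary nontrivially valued field, in particular in mixed characteristic, using no leading term sort other than $\RV$. Balls are replaced by discs, their Galois twisted forms. We prove cell decomposition and a Fubini theorem, and compute the Grothendieck semiring of semi-algebraic sets modulo the relation identifying bundles of discs with the same base. The answer depends only on the Galois group and its action on $\RV$. It is therefore the same for a perfectoid field and for its tilt, which extends the Fontaine--Wintenberger correspondence from finite sets to all dimensions. We also obtain a motivic volume carrying an action of the whole Galois group, wild inertia included. Resolution of singularities is not used.
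\end{abstract}

\maketitle

\section{Introduction}

Since the work of Denef \cite{Denef} and Pas \cite{Pas}, integration over valued fields has rested on cell decomposition. Cluckers and Loeser \cite{CLb} isolated the mechanism in the notion of $b$-minimality. A definable set is cut into points and balls indexed by an auxiliary set, and its Euler characteristic is the class of the index set, modulo the relations $J$ between different decompositions. They proposed to study the image and the kernel of this invariant, as well as $J$, and they raised the possibility of dispensing with the higher leading term sorts $\RV_n$ in mixed characteristic. In residue characteristic zero this study was carried out by Hrushovski and Kazhdan \cite{HK}, whose isomorphism theorem has been extended by Stout and Vermeulen \cite{SV}. In mixed characteristic, the cell decompositions of \cite{CLb} \cite{CHRV} need all the $\RV_n$, and the motivic integrals of \cite{LS} \cite{CLall} need a discrete valuation. Stout and Vermeulen point out that even the statement of an isomorphism theorem is unclear there, because the inverse of Frobenius on the residue field does not lift. They suggest that such a theorem might allow one to tilt motivic measures over perfectoid fields.

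In this paper we state and prove such a theorem, over every nontrivially valued field $F$. The obstacle to working with $\RV$ alone is wild ramification: $z\mapsto z^p$ maps a ball onto a ball, and leading terms do not separate the points of a fiber. We make no attempt to separate them. A wild cover of a ball is accepted as a cell, provided it is itself a ball in a coordinate defined over algebraic parameters. We call such a set a disc. Likewise, an auxiliary set is only required to embed in a power of $\RV$ over algebraic parameters. Our main result, Theorem \ref{main}, is an isomorphism of semirings
$$
K_0^+(\VF_F)/I\ \simeq\ K_0^+({\rm Aux}_F)[\NN]/J .
$$
Here $I$ identifies two bundles of open discs, or of closed discs, with the same base, and $J$ is generated by two explicit relations. The right hand side only involves the Galois group of $F$ and its action on leading terms. Hence the left hand side is invariant under tilting (Theorem \ref{tilt}). This is an analogue, for cutting and pasting, of Vezzani's tilting equivalence for rigid analytic motives with rational coefficients \cite{Vez}. The relations $I$ cannot be omitted, even over $\mathbf C_p$.

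The general plan, which is to integrate one variable at a time and then to exchange two adjacent variables, comes from \cite{HK}. The geometric input is the uniformization of valued function fields in one variable, due to Kuhlmann and Temkin \cite{Kuh} \cite{Tem}. Radial maps are modeled on Temkin's radial morphisms \cite{Tem2}, and the use of compactness on balls avoiding a subfield follows \cite{CHR}. The main new point is the exchange of two variables. Refining a decomposition so as to suit one order of integration may spoil it for the other order, and we show that suitable alternating refinements terminate.

Section \ref{sdiscs} contains the definitions. Preservation of balls is proved in section \ref{sballs} and cell decomposition in section \ref{scell}. Iterated integrals are constructed in section \ref{sint}, and section \ref{sfub} shows that they do not depend on the coordinates. The main theorem is proved in section \ref{sgr}. The last two sections treat tilting and the motivic volume.

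\section{Discs and auxiliary sets}\label{sdiscs}

\subsection{Preliminary conventions}
Let $F$ be a nontrivially valued field, of any characteristic and residue characteristic. We work in a large saturated algebraically closed valued extension $K$ of $F$, with valuation ring $\cO$, maximal ideal $\mm$, residue field $k$, and multiplicative value group $\Gamma$. Let $\rv:K\to\RV=K^\times/(1+\mm)\cup\{0\}$ be the natural map, and let $B(a,r)$ be the open ball $|z-a|<r$. Elements and definable sets may be imaginary. Parameter sets contain $F$. For a subfield $M$ we write $\bar M$ for its algebraic closure and $G_M$ for the group of automorphisms of the valued field $\bar M$ over $M$.

Let $L\supset F$ be a small algebraically closed subfield, hence an elementary substructure. Let $\cG_L$ be the group of automorphisms of $K$ fixing $L$ and $\RV$ pointwise. Call an open ball \emph{$L$-free} if it does not meet $L$. We use the following standard consequences of quantifier elimination, which hold in all characteristics. See \cite{HHM} \cite{Yin}, and the appendix of \cite{CH} for the existence of automorphisms.
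\begin{enumerate}
\item[(Q1)] Every definable subset of $\RV^m$ is definable over $L$ and a tuple $\xi$ from $\RV$. It is then definable over $\rv(L)\cup\xi$ from the multiplication of $\RV$, the addition of $k$ and the order of $\Gamma$. Algebraic closure over $L$ is a pregeometry on $\RV$, and the rank of $\rv(M)$ over $L$ is at most the transcendence degree of $M/L$.
\item[(Q2)] The $\cG_L$-orbit $\Omega(z)$ of $z\in K\setminus L$ is the union of the $L$-free balls containing $z$. In particular $\acl(L\cup\RV)\cap K=L$.
\item[(Q3)] A finite set of tuples from $K$, resp.\ from $\RV$, is coded by a tuple from $K$, resp.\ from $\RV$.
\end{enumerate}
In (Q3) one takes the coefficients of $\prod_a(T+\sum_i a_iU_i)$. In the case of $\RV$ one first sorts the tuples by their norms and computes in the associated graded ring.

\subsection{Bases}\label{bases}
For a parameter set $A$, put $L_A=\acl(A)\cap K$ and $\bar A=\acl(A)\cap(K\cup\RV)$. We call $A$ a \emph{base} if it consists of $F$ and a finite tuple which is interdefinable over $L_A$ with a tuple from $\RV$. The rank of the latter tuple over $L_A$ is denoted by $\rk(A)$. By (Q3), it is enough that $A\subset\dcl(\bar A)$.

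An $A$-definable set $E$ is \emph{admissible} if $Ae$ is a base for all $e\in E$. It is \emph{auxiliary} if moreover $L_{Ae}=L_A$ for all $e$. By compactness, this means that $E$ has an $(A\cup L_A)$-definable injection into some $\RV^m$. \emph{Coordinates} on an admissible set $E$ are given by an $A$-definable map $x:E\to K^m$ each of whose fibers $E_a$ is auxiliary over $Aa$. They exist by (Q3) and compactness.

\begin{lem}\label{ball}
An open ball $\omega$ which is algebraic over a base $A$ is $\bar A$-definable.
\end{lem}
\begin{proof}
Put $L=L_A$. The radius of $\omega$ is $A$-definable, which settles the case where $\omega$ meets $L$. Otherwise $\omega\subset\Omega(z)$ for $z\in\omega$. Its $\cG_L$-orbit is finite, so $\omega=\Omega(z)$. Thus $\omega=c+\rv^{-1}(\alpha)$ with $c\in L$, and $\alpha$ is algebraic over $A$.
\end{proof}

\begin{lem}\label{rank}
Let $A'\subset\dcl(A)$ be bases such that $L_A/L_{A'}$ has transcendence degree at most one. Suppose that $A\subset\acl(L_A\xi)$, with $\xi$ a tuple from $\RV$. Then $\bar A'\cap\RV$ has rank at most one over $L_{A'}\xi$. In particular $\rk(A')\leq\rk(A)+1$.
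\end{lem}
\begin{proof}
Lift a basis of $\xi$ over $L_{A'}$ to a tuple $a$ from $K$. Let $M'$ and $M$ be the algebraic closures of $L_{A'}(a)$ and $L_A(a)$. By (Q1), $\rv(M')$ is algebraic over $L_{A'}\xi$, and $\rv(M)$ has rank at most one over $\rv(M')$. Since $M$ is a model, $\bar A'\cap\RV\subset\rv(M)$.
\end{proof}

\subsection{Discs, lines and cones}\label{dlc}
A bijection $h$ between open balls is an \emph{affinity} if $\rv((h(z)-h(z'))/(z-z'))$ is constant for $z\neq z'$. It sends balls to balls, multiplies radii by a constant, and is affine on the set of maximal open balls of any closed ball.

Let $A$ be a base. An $A$-definable set $D$ is a \emph{disc} over $A$ if there is an $\bar A$-definable bijection $\varphi$ from an open ball onto $D$ such that $\varphi'^{-1}\varphi$ is an affinity for each of the finitely many $A$-conjugates $\varphi'$ of $\varphi$. These maps are the \emph{charts} of $D$. Once they are chosen we may speak of the balls of $D$. A \emph{line} is defined in the same way, with charts $k\to D$ differing by affine maps. A \emph{cone} is defined with charts $\{\xi\in\RV\mid0<|\xi|<1\}\to D$ differing by multiplication by elements of $k^\times$.

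A \emph{bundle} of discs, lines or cones is an $A$-definable map $E'\to E$ of admissible sets whose fiber at each $e$ is a disc, line or cone over $Ae$. Adapting \cite{CLb}, we call \emph{$b$-map} an $A$-definable surjection $E\to S$, with $S$ auxiliary, whose fiber at each $s$ is a point or a disc over $As$.

All these properties, and the inequality $\rk\leq n$, are witnessed by formulas. For a disc, for instance, the formula describes a finite set of parameters for the charts. So if such a property holds at one value of a parameter, it holds on a definable set containing that value. This is what we use when we pass from fibers to families by compactness. In particular the charts in a bundle can be, and always are, taken from a definable family.

\begin{definition}\label{ring}
A \emph{weigh}\emph{ted set} over $A$ is an admissible set $E$ with an $A$-definable map $n:E\to\NN$ of finite image such that $\rk(Ae)\leq n(e)$ for all $e$. Let $K_0^+({\rm Aux}_A)[\NN]$ be the monoid of isomorphism classes of weighted auxiliary sets. Write $[S]_n$ for the class of $S$ with constant weight $n$. Let $J$ be the congruence generated by the following relations, whenever all terms are weighted sets:
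\begin{enumerate}
\item[(R1)] $[S']_n=[S\times k]_n$ for a bundle of lines $S'\to S$;
\item[(R2)] $[S']_{n+1}+[S]_n=[S]_{n+1}$ for a bundle of cones $S'\to S$.
\end{enumerate}
We denote the quotient by $\cR(A)$. Cartesian product, with weights added, makes $\cR(F)$ a semiring.
\end{definition}

For the trivial cone, (R2) is the relation $I_{\rm sp}$ of \cite{HK}.

\begin{lem}\label{fiber}
Let $E$ and $E'$ be weighted sets over $A$, with maps to an admissible set $T$ whose fibers are auxiliary. Suppose that $[E_t]=[E'_t]$ in $\cR(At)$ for all $t$. Then one passes from $E$ to $E'$ by finitely many steps, each of which is an isomorphism over $T$, or the replacement of a subset by means of \textup{(R1)} or \textup{(R2)}, with $S$ now a set with auxiliary fibers over $T$. In particular $[E]=[E']$ in $\cR(A)$ if $T$ is auxiliary.
\end{lem}
\begin{proof}
The equality at $t$ is given by finitely many steps, and these remain valid on an $A$-definable set containing $t$. Finitely many such sets cover $T$. Make them disjoint and treat them in turn.
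\end{proof}

\section{Preservation of balls}\label{sballs}

Definable functions need not be injective on large balls, so the Jacobian property has to be weakened.

\begin{definition}
A definable map $g$ from an open ball $\omega$ onto an open ball $\beta$ is \emph{radial} if there is an increasing bijection $g_*:(0,\rad\omega]\to(0,\rad\beta]$ such that
$$g(B(z,r))=B(g(z),g_*(r))\quad\mbox{for all $z\in\omega$ and $r\leq\rad\omega$.}$$
\end{definition}

A radial map has finite fibers, since an infinite fiber would contain a ball. The preimage of an open ball in $\beta$ is a finite disjoint union of open balls of the same radius, each mapping onto it.

\begin{theorem}[{\cite[Theorem 2.1.8]{Tem}}]\label{temkin}
Let $N/L$ be a finitely generated extension of valued fields of transcendence degree one, with $L$ algebraically closed. Then $N$ is unramified over $L(u)$ for some $u\in N$.
\end{theorem}

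By the local structure of \'etale algebras, $N=L(u)[t]$, where $t$ is a root of a monic polynomial $h$ over the valuation ring of $L(u)$, and the residue $\bar t$ is a simple root of the reduction of $h$. In particular $N\subset\dcl(L,u,\bar t)$.

\begin{prop}\label{radial}
Let $g$ be an $(L\cup\RV)$-definable partial map $K\to K$, defined at $z\notin L$. If $g(z)\in L$, then $g$ is constant on $\Omega(z)$. Otherwise $g$ is radial on every $L$-free ball $\omega\ni z$, and $\omega\mapsto g(\omega)$ is a bijection from these balls to the $L$-free balls containing $g(z)$. If moreover $g$ is injective on $\omega$, and $L(z)$ and $L(g(z))$ have the same separable closure, then $g$ is an affinity on $\omega$.
\end{prop}
\begin{proof}
The map $g$ commutes with $\cG_L$, which gives the first assertion. Suppose that $g(z)\notin L$. It is algebraic over $L(z)$ by (Q2). Apply Theorem \ref{temkin} to $N=L(z,g(z))$. For $u'\in\Omega(u)$, the polynomial $h$ specialized at $u'$ has the same reduction, hence a unique root $t(u')$ with residue $\bar t$. Expressing $z$ and $g(z)$ as polynomials in $t$ over $L(u)$, we get $\cG_L$-equivariant surjections
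$$f_1:\Omega(u)\to\Omega(z),\qquad f_2=g\circ f_1:\Omega(u)\to\Omega(g(z))$$
with finite fibers. The map $f_1$ is injective, since $u\in N\subset\dcl(L,z,\RV)$.

Consider any nonconstant function $f$ on an open ball given by formulas of this shape: the rational coefficients have no poles on the ball, and the reduction of $h$ is constant with a chosen simple root. Over a complete algebraically closed field with value group $\mathbf R_{>0}$, Hensel's lemma shows that $f$ is a bounded power series. If $\sum a_i(u'-c)^i$ is its expansion at $c$, then $f(B(c,r))$ is the open ball of radius $\sup_{i\geq1}|a_i|r^i$ around $f(c)$. So $f$ satisfies the definition of a radial map, except that $f_*$ may depend on $c$. If $f$ is injective and $f'$ is not identically zero, then $f$ has Weierstrass degree one and is an affinity. For formulas of given complexity these statements are first order. They hold in $K$, by completeness of the theory in given characteristics.

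Apply this to $f_1$ and $f_2$ on the $L$-free balls containing $u$. By transitivity of $\cG_L$, the functions $f_{i*}$ do not depend on the center, so the $f_i$ are radial. The images of these balls exhaust $\Omega(f_i(u))$. Hence every $L$-free ball around $f_i(u)$ which is smaller than this orbit is such an image. The orbit itself is an open ball exactly when $N/L$ is not immediate, and then so is $\Omega(u)$. This proves the second assertion for the $f_i$, hence for $g=f_2f_1^{-1}$. Under the last hypothesis $N$ is separable over $L(z)$ and over $L(g(z))$. So both $f_i$ have nonzero derivative, and both are affinities.
\end{proof}

\section{Cell decomposition}\label{scell}

In this section $A$ is a base, $L=L_A$, and $E$ is an admissible set with one coordinate $x:E\to K$. The letter $P$ denotes a nonempty finite $A$-definable subset of $K$. Every finite subset of $L$ lies in such a set. So, by compactness, a first order property of open balls, with parameters in $A\cup L$, which holds for all $L$-free balls holds for all balls missing a large enough $P$. By a \emph{family} we mean an $(A\cup L)$-definable family indexed by a subset of some $\RV^m$.

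\begin{lem}\label{param}
Let $e\in E$ with $x(e)\notin L$. There are $z\in K$ and a tuple $\xi$ from $\RV$, algebraic over $Ae$, such that $e$ and $z$ are interdefinable over $L\xi$, and $L(z)$ and $L(x(e))$ have the same separable closure.
\end{lem}
\begin{proof}
Since $A$ and $Ae$ are bases, there is such a $\xi$ with $A\subset\dcl(L\xi)$ and $e\in\dcl(L\xi a)$, for a tuple $a$ algebraic over $L(x(e))$. Applying Frobenius, we may take $a$ separable. The code $c$ of the set of conjugates of $a$ over $L\xi e$ is again separable, and $e$ is interdefinable over $L\xi$ with $(x(e),c)$. Let $z$ be given by Theorem \ref{temkin} for $L(x(e),c)$, and add $\bar t$ to $\xi$.
\end{proof}

\subsection{Canonical discs}\label{canon}
The lemma gives an $L\xi$-definable partial injection $\varphi:K\to E$ with $\varphi(z)=e$. Let $\beta\ni x(e)$ be $L$-free. By Proposition \ref{radial} there is a unique $L$-free ball $\omega\ni z$ with $x\varphi(\omega)=\beta$. Put $D(e,\beta)=\varphi(\omega)$.

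Let $\theta:K\to E$ be any $(L\cup\RV)$-definable partial map with $\theta(u)=e$. Proposition \ref{radial}, applied to $\varphi^{-1}\theta$, shows that $D(e,\beta)$ is also the image under $\theta$ of the $L$-free ball around $u$ which $x\theta$ maps onto $\beta$. Hence the sets $D(e,\beta)$ do not depend on choices, and they partition $x^{-1}(\beta)$. Each lies in one $\cG_L$-orbit.

\begin{theorem}[Cell decomposition]\label{cd}
There is a set $P_0$ such that the sets $D(e,\beta)$ extend, $A$-definably, to all open balls $\beta$ missing $P_0$, with the following properties.
\begin{enumerate}
\item If $\beta$ is definable over a base $A'\supset A$, then $e\mapsto D(e,\beta)$ is a $b$-map on $x^{-1}(\beta)$ over $A'$. Its fibers are discs, and in their charts $x$ is radial with image $\beta$. One has $D(e,\beta')\subset D(e,\beta)$ for $\beta'\subset\beta$.
\item For $P\supset P_0$, the points of $x^{-1}(P)$ and the discs $D(e,\beta)$, with $\beta$ maximal among the open balls missing $P$, are the fibers of a $b$-map on $E$.
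\end{enumerate}
\end{theorem}

We call the map in (2) the \emph{standard $b$-map} attached to $P$.

\begin{proof}
Each $\varphi$ of \ref{canon} belongs to a family of partial injections. Shrinking their domains, we may assume that every point of $E$ is in the image for only finitely many parameters, and that $(z,x\varphi(z))$ always lies on a fixed curve over $L$ which is separable over both axes. By compactness, finitely many such families cover all $e$ with $x(e)\notin L$. Add their $A$-conjugates. Call \emph{chart over $\beta$} the restriction of one of these injections to an open ball on which $x\varphi$ is radial with image $\beta$.

For $L$-free $\beta$, the images of the charts over $\beta$ are the sets $D(e,\beta)$. So they partition $x^{-1}(\beta)$, and by Proposition \ref{radial} two charts with the same image differ by an affinity. These two properties are first order, so they hold for $\beta$ missing some $P_0$. For such $\beta$ let $D(e,\beta)$ be the image containing $e$. The inclusion in (1) is obtained by restricting charts.

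A given image $D$ has finitely many charts, so their parameters are algebraic over $AD$. The domain of a chart is algebraic over $A$, its parameters and $\beta$. Now (1) follows from Lemma \ref{ball} and \ref{bases}. The maximal balls missing $P$ have the form $c+\rv^{-1}(\alpha)$ with $c\in P$. They form an auxiliary set, and (2) follows.
\end{proof}

\begin{prop}[Refinements]\label{funct}
Given the data below, the following hold for all $\beta$ missing a large enough $P$.
\begin{enumerate}
\item An $A$-definable map from $E$ to an auxiliary set is constant on each $D(e,\beta)$.
\item Let $Q\subset L$ be finite and let $\theta$ run over a family of partial maps $K\to E$. If $x\theta(u)\in\beta$, then there is an open ball $\omega\ni u$ missing $Q$, on which $x\theta$ is defined and radial, with $\theta(\omega)=D(\theta(u),\beta)$.
\item Let $E'$ be another admissible set with one coordinate. The members of a family of maps $E'\to E$ commuting with the coordinates send each $D(e',\beta)$ onto some $D(e,\beta)$.
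\end{enumerate}
\end{prop}
\begin{proof}
For $L$-free $\beta$ this follows from \ref{canon}, and the statements are first order.
\end{proof}

\section{Iterated integrals}\label{sint}

Let $E$ be a weighted set and $\rho:E\to S$ a $b$-map. We always require the weight to be constant on the fibers. If it equals $n$ on the fiber at $s$, we give $s$ the weight $n$ when the fiber is a point, and $n+1$ when it is a disc. By Lemma \ref{rank}, $S$ is a weighted set.

\begin{lem}\label{disc}
Let $D$ be a disc over $A$ with constant weight $n$. Let $\rho:D\to S$ be a $b$-map whose fibers are points and open balls of $D$. Then $[S]=[\pt]_{n+1}$ in $\cR(A)$.
\end{lem}
\begin{proof}
By (Q2) and compactness, applied in the charts, there is a finite $A$-definable $Q\subset D$ such that $\rho$ is constant on open balls missing $Q$. We use induction on the size of $Q$. We may assume that $\rho$ is not constant. Then $Q$ is nonempty, so $\rk(A)\leq n$.

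Let $C$ be the set of pairs of distinct points of $D$, modulo equality of $\rv(z-z')$ in a chart. It is a cone. Let $b$ be the smallest closed ball or point containing all fibers that meet $Q$. The fibers outside $b$ are the maximal open balls of $D\setminus b$. Pairing them with any point of $b$ identifies them with the part $C_{>b}$ of $C$ where the norm exceeds the radius of $b$. If $b$ is a point, then $[S]=[C]_{n+1}+[\pt]_n$ and (R2) applies.

Otherwise the maximal open balls $t$ of $b$ form a line $\ell$. Each $t$ is a union of fibers. If $t$ contains all of $Q$, it is a single fiber, by minimality of $b$. Induction applies to all other $t$. By Lemma \ref{fiber},
$$[S]=[\ell]_{n+1}+[C_{>b}]_{n+1}.$$
With the obvious notation, $C_{=b}\sqcup\pt$ is a line and $C_{<b}$ is a cone. So (R1) and (R2) give
$$[\ell]_{n+1}=[C_{=b}]_{n+1}+[\pt]_{n+1}=[C_{=b}]_{n+1}+[C_{<b}]_{n+1}+[\pt]_n.$$
Again $[S]=[C]_{n+1}+[\pt]_n=[\pt]_{n+1}$.
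\end{proof}

\begin{prop}\label{one}
Let $E$ be a weighted set with one coordinate. Then the class $\int E:=[S]$ in $\cR(A)$ does not depend on the $b$-map $\rho:E\to S$.
\end{prop}
\begin{proof}
Apply Proposition \ref{funct} (1) to $\rho$ and (2) to the charts of its discs. For large $P$, the standard $b$-map refines $\rho$ and cuts each disc of $\rho$ into points and open balls of that disc. By Lemmas \ref{disc} and \ref{fiber} it gives the same class as $\rho$. One $P$ serves for any two $b$-maps.
\end{proof}

\begin{lem}\label{outer}
Let $E$ and $E'$ be weighted sets with one coordinate. If $[E_a]=[E'_a]$ in $\cR(Aa)$ for all $a\in K$, then $\int E=\int E'$.
\end{lem}
\begin{proof}
By Lemma \ref{fiber} it suffices to prove the following. If $E'\to E$ is a bundle of lines or of cones, then so is the induced map $S'\to S$ between the images of the standard $b$-maps, for large $P$. There is nothing to prove above $P$.

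Consider first lines. Let $\widetilde E\to E$ be the finite cover whose fiber at $e$ parameterizes the charts $\theta:k\to E'_e$. Transition of charts defines a map $g$ from $\widetilde E\times_E\widetilde E$ to the affine group of $k$. Choose $P$ so that $g$ is constant on discs, and so that all projections, and all maps $(e,\theta)\mapsto\theta(u)$ with $u\in k$, send discs onto discs.

Let $s\in S$ correspond to a disc $D$, and let $\widetilde D$ be one of the finitely many discs above it. Sending $u$ to the disc $\{\theta(u)\mid(e,\theta)\in\widetilde D\}$ defines a surjection $q:k\to S'_s$. One has $q(u)=q(u')$ exactly when $u'=h(u)$ for some $h$ in the finite set $H=g(\widetilde D\times_D\widetilde D)$. As this is an equivalence relation, $H$ is a group. The polynomial $\prod_{h\in H}h(u)$ identifies $k/H$ with $k$, and we get an $\overline{As}$-definable bijection $k\to S'_s$. Another choice of $\widetilde D$ changes $q$ by an affine substitution. Two $H$-invariant polynomials of degree $|H|$ are affine functions of each other. So the resulting bijections differ by affine maps, and $S'_s$ is a line.

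For cones the proof is the same. The group $H$ is then a finite subgroup of $k^\times$, and the quotient map is $\xi\mapsto\xi^{|H|}$.
\end{proof}

\subsection{Reductions}\label{red}
Let $E$ be a weighted set with coordinates $(x_1,\ldots,x_m)$. By Theorem \ref{cd} and compactness, there is an $A$-definable map $E\to E_1$ over $K^{m-1}$ which is a $b$-map on each fiber of $(x_1,\ldots,x_{m-1})$. Then $E_1$ is a weighted set with $m-1$ coordinates. After $m$ steps we reach a weighted auxiliary set, called a \emph{reduction} of $E$. By Proposition \ref{funct}, the steps can be chosen so that a given map from $E$ to an auxiliary set factors through them.

\begin{prop}\label{iter}
Let $E$ and $E'$ have $m$ coordinates, and suppose that $[E_a]=[E'_a]$ in $\cR(Aa)$ for all $a\in K^m$. Then all reductions of $E$ and of $E'$ have the same class in $\cR(A)$.
\end{prop}
\begin{proof}
Stop both reductions before the last step. The fibers of the resulting sets at $a_1\in K$ are reductions of $E_{a_1}$ and $E'_{a_1}$. They have the same class by induction on $m$. Apply Lemma \ref{outer}.
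\end{proof}

\section{The Fubini Theorem}\label{sfub}

\begin{theorem}\label{fubini}
The class $\int E\in\cR(A)$ of a reduction of a weighted set $E$ does not depend on the coordinates.
\end{theorem}

\subsection{First reductions}\label{first}
Appending further functions to a system of coordinates does not change the class, since the additional steps can be taken to be identities. Concatenating two systems, we see that it suffices to treat a permutation, hence an exchange of adjacent coordinates. By Proposition \ref{iter} we may assume that there are just two coordinates $(x,y)$.

Suppose that $E$ maps to an auxiliary set $T$ and that the two orders agree on each $E_t$ over $At$. Then they agree on $E$, by \ref{red} and Lemma \ref{fiber}. By (Q3), each $e$ is algebraic over $A$, $x(e)$, $y(e)$ and a tuple from $\RV\cap\dcl(Ae)$. So we may assume that the weight $n$ is constant and that the fibers of $(x,y)$ have at most $N$ elements.

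Put $L=L_A$. Let $U\subset K^2$ be definable over a base $A'\supset A$ with $L_{A'}=L$, and let $E_U$ be its preimage. Call $U$ \emph{good} if the two orders give the same class for $E_U$ in $\cR(A')$. As just noted, $U$ is good if it is partitioned into good sets by a map to an auxiliary set.

A subset $U$ of a curve over $L$ is good. Indeed, we may assume that $U$ lies in finitely many vertical lines, or in finitely many horizontal lines, or is finite over both axes. In each case $E_U$ has one coordinate, and in either order one of the two steps can be taken to be the identity. So both orders compute the class of a $b$-map on $E_U$, and Proposition \ref{one} applies.

\subsection{The curve $\Delta$}\label{delta}
Apply Theorem \ref{cd} to each $x^{-1}(a)$, with the coordinate $y$. By compactness the construction can be made uniformly in $a$. We get finite sets $P_a$ and, for each open ball $\beta$ missing $P_a$, a partition of $E_{\{a\}\times\beta}$ into at most $N$ discs. We call them \emph{vertical discs}. Let $\nu_v(a,b,r)$ be their number for $\beta=B(b,r)$, and put $\nu_v(a,b,r)=0$ if this ball meets $P_a$.

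For fixed $b$, (Q2) and compactness give a finite set $Q_b$ such that all the functions $a\mapsto\nu_v(a,b,r)$ are constant on open balls missing $Q_b$. Again this is uniform in $b$. The unions of the $\{a\}\times P_a$ and of the $Q_b\times\{b\}$ lie in a curve over $L$. Do the same in the horizontal direction. Let $\Delta$ be an $A$-definable curve containing these four sets and the coordinate axes.

\subsection{Boxes and tubes}
We consider sets $U\subset K^2\setminus\Delta$, definable over a base $A'$ as above, of the form
$$
U=\bigcup_{\sigma}f(\sigma)\times g(\sigma).
$$
Here $f$ and $g$ are radial maps on an open ball $\omega$, and $\sigma$ runs over the open balls in $\omega$ of a fixed radius $s\leq\rad\omega$. If $s=\rad\omega$, then $U$ is a product of two open balls, and we call it a \emph{box}. If $s<\rad\omega$ and the map
$$\theta:z\mapsto\{f(z)\}\times g(B(z,s))$$
is $(L\cup\RV)$-definable, we call $U$ a \emph{tube}.

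In both cases each vertical fiber of $U$ is a finite union of open balls of the same radius. These \emph{vertical balls} are the $\theta(z)$. Let $U_v$ be the set of them, and $E_v$ the set of vertical discs above them. By Lemma \ref{ball} and Theorem \ref{cd}, both are admissible with coordinate $x$, and $E_U\to E_v$ is the first step of a reduction. Define $U_h$ and $E_h$ symmetrically.

Call $U$ \emph{vertically split} if $E_v$ has a $b$-map whose fibers are discs in whose charts $x$ is radial with image $x(U)$. There are then finitely many fibers. Define \emph{horizontally split} likewise.

\begin{lem}\label{split}
A box or tube which is split in both directions is good.
\end{lem}
\begin{proof}
Let $X_1,\ldots,X_d$ and $Y_1,\ldots,Y_{d'}$ be the preimages in $E_U$ of the discs of $E_v$ and of $E_h$. The two reductions are the finite sets $\{X_i\}$ and $\{Y_j\}$, with weight $n+2$. We need an $A'$-definable bijection between them.

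Work in a large elementary extension of $K$. A point of an open ball is \emph{generic} over a model if it lies in no smaller open ball defined over that model. The generic points form one type. A radial map defined over the model sends $z$ to a generic point if and only if $z$ is generic. Call $(a,b)\in U$ vertically generic if $a$ is generic in $x(U)$ over $K$, and $b$ is generic in its vertical ball over $\overline{K(a)}$. Using first a chart of a disc of $E_v$ and then a chart of a vertical disc, we see that the points of $X_i$ above vertically generic points form exactly one type over $K$. So they lie in a single $Y_{j(i)}$. The map $X_i\mapsto Y_{j(i)}$ is invariant under automorphisms over $A'$, hence $A'$-definable.

We claim that it is onto. Let $(a,b)$ be vertically generic. Write $a=f(z)$ and $b=g(z')$ with $z,z'$ in the same $\sigma$. Then $z'$ is generic in $\omega$ over $K$. For a box this holds because $b$ is generic, and for a tube because $z$ is generic and $s<\rad\omega$. Now each $Y_j$ contains a horizontal disc at a generic height. It lies above a ball $f(B(z'',s))\times\{g(z'')\}$ with $z''$ generic. Applying an automorphism over $K$, we may take $z''=z'$. The disc then has a point above $(a,b)$, which proves the claim. Thus $d\geq d'$. By symmetry $d'\geq d$, and our map is bijective.
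\end{proof}

\begin{lem}\label{box}
Every box is good.
\end{lem}
\begin{proof}
Let $U=\beta_1\times\beta_2$. By the choice of $\Delta$, the number $\nu_v(U)$ of vertical discs above $\{a\}\times\beta_2$ is the same for all $a\in\beta_1$. Define $\nu_h(U)$ similarly. We use descending induction on $\nu_v(U)+\nu_h(U)\leq2N$.

Take finite sets $P_1$ and $P_2$ defining standard $b$-maps on $E_v$ and $E_h$, so large that $\beta_i$ is a union of points of $P_i$ and of maximal balls missing $P_i$. The products of these pieces partition $U$ over an auxiliary set. By \ref{first} we need only treat the boxes $U'=\beta'_1\times\beta'_2$ among them. Every vertical disc above $\{a\}\times\beta_2$ contains at least one above $\{a\}\times\beta'_2$. Hence $\nu_v(U')\geq\nu_v(U)$. If equality holds, then the set $E'_v$ attached to $U'$ maps bijectively onto the part of $E_v$ above $\beta'_1$, so $U'$ is vertically split. The same holds horizontally. Thus either Lemma \ref{split} or the induction hypothesis applies to $U'$.
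\end{proof}

\begin{lem}\label{tube}
Every tube is good.
\end{lem}
\begin{proof}
We use induction on the maximal number of horizontal balls of $U$ at one height. Let $P_2$ be given by Theorem \ref{cd} for $E_h$. Then choose $P_1$ so large that it defines standard $b$-maps on $U_v$ and $E_v$, that Proposition \ref{funct} applies to $\theta$ and to $E_v\to U_v$, and that the following holds. For each $b\in P_2$, an open ball missing $P_1$ is contained in, or disjoint from, the horizontal fiber of $U$ at $b$.

The standard $b$-map on $U_v$ partitions $U$. The pieces above $P_1$ lie in a curve. Any other piece $U'$ is the union of the balls in $\theta(\omega')$, for an open ball $\omega'\subset\omega$ such that $f(\omega')$ is a maximal ball missing $P_1$. If $\rad\omega'\leq s$, then $U'$ is a box. Otherwise $U'$ is the tube defined by $\omega',f,g,s$. It is vertically split, since $E_v\to U_v$ sends discs onto discs.

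The ball $y(U')=g(\omega')$ misses $P_2$. Indeed, for $b\in g(\omega')$ the horizontal fiber of $U$ at $b$ meets $f(\omega')$. It cannot contain $f(\omega')$, being a finite union of smaller balls. So if $U'$ is the whole part of $U$ above $y(U')$, it is also horizontally split, by Theorem \ref{cd}, and Lemma \ref{split} applies.

If not, some point of $U\setminus U'$ has its height in $g(\omega')$. This point lies in the tube $U''$ defined by a ball $\omega''$ with $\rad\omega''=\rad\omega'$ and $g(\omega'')=g(\omega')$. The balls $f(\omega')$ and $f(\omega'')$ have the same radius. Either they are disjoint, or they are equal, in which case $\theta(\omega')$ and $\theta(\omega'')$ are distinct fibers of the standard $b$-map. In both cases $U''$ is disjoint from $U'$. Therefore $U'$ has fewer horizontal balls than $U$ at every height in $y(U')$, and induction applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fubini}]
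It remains to cut $K^2\setminus\Delta$ into good sets. The maximal vertical open balls in $K^2\setminus\Delta$ form an admissible set $V$ with coordinate $x$. Apply Theorem \ref{cd} to $\Delta$ with its vertical lines removed. We get a family of maps $z\mapsto(f(z),g(z))$ covering $\Delta$ above all but finitely many values of $x$. By Proposition \ref{radial} and compactness there is a finite $Q\subset L$ such that each $g$ is constant or radial on every open ball in its domain missing $Q$.

Apply Proposition \ref{funct} (2) to $Q$ and to the family of partial maps $K\to V$ given by
$$\theta(z)=\{f(z)\}\times(g(z)+\rv^{-1}(\alpha)),\qquad\alpha\in\RV\setminus\{0\}.$$
For large $P$, each standard disc of $V$ is some $\theta(\omega)$, with $f$ radial and $g$ constant or radial on $\omega$. If $g$ is constant or $\rad g(\omega)\leq|\alpha|$, the union of the balls in $\theta(\omega)$ is a box. Otherwise it is a tube, defined by $f$, by $g+w$ for any $w\in\rv^{-1}(\alpha)$, and by $s=g_*^{-1}(|\alpha|)$. The rest of $K^2$ lies in a curve. So $K^2$ is good, by \ref{first} and Lemmas \ref{box} and \ref{tube}.
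\end{proof}

\section{Grothendieck semirings}\label{sgr}

\subsection{}
Let $K_0^+(\VF_F)$ be the semiring of $F$-definable subsets of the $K^m$, up to $F$-definable bijection. Say that $X$ is a \emph{bundle of closed discs} over $E$ if it is a bundle of discs over a bundle of lines over $E$. The model is $\cO\to k\to\pt$. Let $I$ be the congruence generated by the relations $[X]=[X']$, where $X$ and $X'$ are both bundles of discs, or both bundles of closed discs, over the same admissible set. A subset of $K^m$ is regarded as a weighted set of weight $0$.

\begin{theorem}\label{main}
For every nontrivially valued field $F$, integration induces an isomorphism of semirings
$$\int:\ K_0^+(\VF_F)/I\ \longrightarrow\ \cR(F)=K_0^+({\rm Aux}_F)[\NN]/J.$$
\end{theorem}

We first construct the inverse map, which is a variant of the lifting map of \cite{HK}.

\subsection{Lifts}
Let $E$ be a weighted set over $F$, of constant weight $n$. A \emph{frame} is an $F$-definable map $f:E\to(\RV\setminus\{0\})^n$ such that each $e$ is algebraic over $L_{Fe}$ and $f(e)$. Frames exist. Indeed, by (Q3), $e$ is algebraic over $L_{Fe}$ and a tuple from $\RV\cap\dcl(Fe)$; extract a basis, pad it with $1$'s, and use compactness. Put
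$$\cL(E,f)=\{(a,e)\in K^n\times E\mid\rv(a)=f(e)\}.$$
An element $(a,e)$ is definable from a tuple of $K$ algebraic over it. By (Q3) it is interdefinable over $F$ with a tuple of $K$. So $\cL(E,f)$ has a class in $K_0^+(\VF_F)$.

\begin{lem}\label{lift}
Modulo $I$, this class does not depend on $f$. The resulting additive map $\cL$ on weighted sets respects \textup{(R1)} and \textup{(R2)}.
\end{lem}
\begin{proof}
If two frames differ in one component, then both lifts are bundles of balls over the set obtained by forgetting that component of $a$. By basis exchange, any two frames are connected at each $e$ by such changes and by permutations. Compactness gives the first assertion.

Let $S'\to S$ be a bundle of lines, with $S'$ of weight $n$. Then $\rk(Fs)\leq n-1$ for $s\in S$. Take a frame $f$ of $S$ of length $n-1$ and extend it to a frame of $S'$. Then $\cL(S')$ is a bundle of closed discs over $\cL(S,f)$, and so is $\cL(S\times k)$. This gives (R1).

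Let $S'\to S$ be a bundle of cones, with $S$ of weight $n$, and put $X=\cL(S,f)$. A point of $X$ is interdefinable with a tuple generating a field $M$. We claim that the corresponding cone is $M$-definably isomorphic to $\{\eta\in\RV\mid0<|\eta|<r\}$ for some $M$-definable $r$. Let $\theta$ be a chart. Its conjugates are $\eta\mapsto\theta(c_g\eta)$, for a cocycle $c:G_M\to k^\times$. The wild inertia group acts trivially on $k\cap\rv(\bar M)$ and has no nontrivial character with values in $k^\times$. So $c$ comes from the Galois group $H$ of a finite tame extension $M'$ of the henselization of $M$. This group acts faithfully on $\rv(M')$. By independence of characters, $\xi=\sum_{g\in H}c_g\,g(\zeta)$ is nonzero for some $\zeta\in\rv(M')$, the sum being taken in the graded ring. Then $c_g\,g(\xi)=\xi$, so $\eta\mapsto\theta(\xi\eta)$ is $G_M$-invariant. The claim follows.

By the claim and compactness, there is a definable $r:X\to\Gamma$ such that $\cL(S')$ and $\{(x,z)\mid x\in X,\ 0<|z|<r(x)\}$ are both bundles of balls over $X\times_SS'$. Adding $X$ to the latter set gives a bundle of balls over $X$. Modulo $I$ this is $X\times(1+\mm)$, the lift of $[S]_{n+1}$. This gives (R2).
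\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{fubini}, $\int X$ is invariant under definable bijections, and it is additive. Let $X\to E$ be a bundle of discs. Choose coordinates on $E$, and append a function on $X$ which is finite-to-one on each disc; piecewise, a coordinate of $X$ will do. Then $X\to E$ is the first step of a reduction. So $\int X$ is the integral of $E$ with weight $1$. If $X$ is a bundle of closed discs over $E$, Proposition \ref{iter} and (R1) show in turn that $\int X$ is the integral of $E\times k$ with weight $1$. Hence $\int$ factors through $I$.

By Lemma \ref{lift}, $\cL$ defines a map from $\cR(F)$ to $K_0^+(\VF_F)/I$, which is clearly multiplicative. Forgetting the components of $a$ one at a time is a reduction of $\cL(S,f)$. So $\int\cL(S)=[S]_n$.

It remains to see that $X$ is equivalent modulo $I$ to the lift of one of its reductions. For this we show that a step $E\to E_1$ can be chosen with $\cL(E)=\cL(E_1)$. Choose a frame $f$ of $E$, and choose the step so that $f$ factors through $E_1$. Where the fibers are points there is nothing to prove. Where they are discs, Lemma \ref{rank} shows that $f$ extends by one component to a frame of $E_1$. Then $\cL(E)$ and $\cL(E_1)$ are both bundles of discs over $\{(a,e_1)\mid\rv(a)=f(e_1)\}$.
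\end{proof}

\begin{example}\label{smooth}
Let $\cX$ be smooth of finite type and relative dimension $d$ over the valuation ring of $F$. Then $\int\cX(\cO)=[\cX(k)]_d$. Indeed, locally there is an \'etale map $\pi:\cX\to\mathbf A^d$. Hensel's lemma identifies $\cX(\cO)$ with the set of $(a,y)\in\cO^d\times\cX(k)$ such that $a$ reduces to $\pi(y)$, and one forgets the $a_i$ in turn.
\end{example}

\section{Tilting}

\begin{prop}\label{depends}
The semiring $\cR(F)$ depends only on the profinite group $G_F$, the structure $\rv(\bar F)$ described in \textup{(Q1)}, and the action of the former on the latter.
\end{prop}
\begin{proof}
The structure $\RV$ is a saturated elementary extension of $\rv(\bar F)$. The finite $F$-definable sets are the finite $G_F$-sets $C$. By (Q1), a subset of $C\times\RV^m$ is $F$-definable if and only if its fibers are definable in $\RV$ over $\rv(\bar F)$ and each $g\in G_F$, acting on parameters, carries the fiber at $c$ to the fiber at $gc$. So the given data determine the structure induced on $\RV$ together with the sets $C$. The auxiliary sets are the quotients of such subsets by definable equivalence relations with finite classes. Their maps and ranks, and the bundles of lines and cones between them, are all defined within this structure.
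\end{proof}

\begin{theorem}\label{tilt}
Let $F$ be a perfectoid field with tilt $F^\flat$. There is a canonical isomorphism of semirings
$$K_0^+(\VF_F)/I\ \simeq\ K_0^+(\VF_{F^\flat})/I.$$
It preserves dimension, and on finite sets it is the Fontaine--Wintenberger correspondence. It matches the sets of integral points of smooth schemes over the two valuation rings whose special fibers are isomorphic.
\end{theorem}
\begin{proof}
We use the following facts from \cite[\S3]{Sch}. If $C$ is the completion of $\bar F$, then $C^\flat$ is a completed algebraic closure of $F^\flat$, and this identifies $G_F$ with $G_{F^\flat}$. The map $x\mapsto x^\sharp$ from $C^\flat$ to $C$ is multiplicative and equivariant, and it induces isomorphisms of value groups and of residue fields. It therefore induces an equivariant isomorphism of leading term structures. Completion does not change these structures. Apply Proposition \ref{depends} and Theorem \ref{main}.

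The relations $I$ preserve dimension and involve no nonempty finite set. The lift of a nonempty set of weight $n$ has dimension $n$, and a finite set is its own reduction. The last assertion follows from Example \ref{smooth}.
\end{proof}

\begin{remark}
Theorems \ref{main} and \ref{tilt} fail without $I$. Let $F=\mathbf C_p$. Let $Y$ be an elliptic curve over $\bar{\mathbf F}_p$ with $j(Y)\notin\mathbf F_p$, let $Y'$ be its Frobenius twist, and let $\cX$ and $\cX'$ be smooth proper lifts. Frobenius is a definable bijection $Y(k)\to Y'(k)$, so $\cX(\cO)$ and $\cX'(\cO)$ have the same integral. It also gives a definable bijection between the constant curves $Y$ and $Y'$ over $F^\flat$.

But there is no $F$-definable bijection $h:\cX(\cO)\to\cX'(\cO)$. In characteristic zero, $F(x)$ and $F(h(x))$ would have the same henselization, hence the same residue field. If $x$ reduces to a generic point, that field is $\bar{\mathbf F}_p(Y)$. A point of $\cX'(\cO)$ either reduces to a generic point, or lies in a residue class $F$-definably isomorphic to $\mm$. So its residue field is $\bar{\mathbf F}_p(Y')$ or is rational over $\bar{\mathbf F}_p$, a contradiction.
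\end{remark}

\section{The motivic volume}

\subsection{}
Call an $F$-definable set \emph{residual} if it embeds in some $k^m$ over $\bar F$. By descent, such a set amounts to a constructible set over the residue field of $\bar F$, up to piecewise universal homeomorphism, with a continuous semilinear action of $G_F$. Let $K_0^{G_F}({\rm Var}^{\rm perf})$ be the Grothendieck ring of residual sets, modulo the relations $[Y']=\LL[Y]$ for bundles of lines $Y'\to Y$, where $\LL=[k]$. A torsor under $(k^\times)^j$ over $Y$ is an iterated bundle of punctured lines, so its class is $(\LL-1)^j[Y]$.

We use the bounded Euler characteristic $\chi$ of definable subsets of $\Gamma^N$, see \cite[\S9]{HK}. It is additive and satisfies Fubini's theorem. It takes the values $1$, $-1$ and $0$ on a point, a bounded open interval and an open half-line. In residue characteristic zero, the following morphism is the motivic volume of \cite{HK} \cite{NP}.

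\begin{theorem}
There is a semiring morphism
$$\Vol:K_0^+(\VF_F)/I\to K_0^{G_F}({\rm Var}^{\rm perf})$$
such that $\Vol(X)=[Y]$ whenever $\int X=[Y]_n$ with $Y$ residual. It commutes with tilting.
\end{theorem}
\begin{proof}
Let $S$ be auxiliary, and let $\iota:S\to\RV^m$ be an injection over $\bar F$. Choose an $F$-definable map $\pi:S\to\Gamma^N$ on each fiber of which $|\iota|$ takes finitely many values. For instance, list in increasing order the nonzero norms of the components of all conjugates of $\iota$. The fibers $S_\gamma$ with $\gamma\in|\bar F^\times|^N$ are residual. We claim that their classes are constant on the pieces of a finite definable partition.

Take any $\gamma\in\Gamma^N$. Choose $\delta_1,\ldots,\delta_r$ in $\Gamma\cap\dcl(F\gamma)$, independent modulo $|\bar F^\times|$, which together with $|\bar F^\times|$ generate a group containing the components of $\gamma$ and the norms occurring in $\iota(S_\gamma)$. The set $\cT=\{\xi\in\RV^r\mid|\xi_i|=\delta_i\}$ is a torsor under $T=(k^\times)^r$. For $\xi\in\cT$, dividing by monomials in $\xi$ gives a bijection $\theta_\xi$ from $S_\gamma$ onto a constructible set $Y$. All $\xi\in\cT$ are conjugate over $\bar F\cup k$, and $\xi$ induces no new structure on $k$. Hence $Y$, the maps $\theta_{t\xi}\theta_\xi^{-1}$ for $t\in T$, and the transitions between Galois conjugates of $\theta_\xi$ are independent of $\xi$. They make $Y$ a residual set with an $F$-definable action of $T$, and $S_\gamma\simeq(Y\times\cT)/T$ over $F\gamma$. This isomorphism persists on a definable set containing $\gamma$.

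Only finitely many stabilizers occur on $Y$, since the algebraic subgroups of $T$ form a countable set. On the stratum $Y_i$ of a given stabilizer, $(Y_i\times\cT)/T$ is a torsor under a split torus over $Y_i/T$. So its class does not depend on $\cT$. The claim follows by compactness.

Put $\epsilon(S)=\int[S_\gamma]\,d\chi(\gamma)$. Every definable map to $\Gamma$ has finite image on each $S_\gamma$. Comparing two choices of $\pi$ with their product, we see that $\epsilon(S)$ does not depend on $\pi$. It is additive and multiplicative. It respects (R1), fiber by fiber. For a bundle of cones $S'\to S$, append to $\pi$ the norm on the cones. The fiber at $(\gamma,r)$ is then a $k^\times$-torsor over $S_\gamma$, and $r$ runs over a half-line. So $\epsilon(S')=0$, and $\epsilon$ respects (R2). Set $\Vol=\epsilon\circ\int$. The construction of $\epsilon$ only uses the data of Proposition \ref{depends}.
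\end{proof}

\begin{example}
Let $X$ be a smooth projective geometrically connected curve of positive genus over $F$, with potentially good reduction $Y$. The group $G_F$ acts on $Y$, and the reduction map $X\to Y$ is $F$-definable for the resulting structure on $Y$. Its fibers are discs, since two \'etale coordinates differ on a residue class by an affinity. Hence $\Vol(X)$ is the class of $Y$ with its Galois action, however wildly the inertia group acts.
\end{example}

\subsection{}
Two questions are left open. We do not know whether the formula of the last example holds for varieties of higher dimension which acquire good reduction over a wild extension, because a wildly twisted polydisc is not known to be fibered in discs. Also, we have treated integration without volume forms. A radial map does not multiply radii by the norm of its derivative, so a theory with volume forms would have to take the different into account.

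\end{document}
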